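\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{QuestionA}{Question A}
\newtheorem*{QuestionB}{Question B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Klain}{Kl}
\DeclareMathOperator{\Grass}{Gr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\relint}{relint}
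\DeclareMathOperator{\pr}{pr}
\numberwithin{equation}{section}

\begin{document}
\title[Mixed volumes and the minimality of flat discs]
{On mixed volumes and the minimality of flat discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The areas defined by the Klain functions of mixed volumes are studied.
It is shown, in every dimension and codimension, that among all compact
sets spanning a flat disc, the disc itself minimizes the volume of the
Minkowski sum with any given convex body. Flat discs are also shown to
minimize Minkowski's relative area and all its mixed versions, although
these areas in general have neither a Crofton formula nor a convex
integrand. This yields smooth integrands which are elliptic in the sense
of Almgren but not polyconvex. The proofs rest on polynomial interpolation.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Klain \cite{klain}, an even, translation-invariant,
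continuous valuation of degree $k$ is determined by a function on the
Grassmannian of $k$-planes, its Klain function. Integrating this function
over the tangent planes of a $k$-dimensional surface gives a notion of
area. Parapatits and Wannerer \cite{PW} studied how positivity passes
between a valuation and its Klain function. They found that it does not
pass well, because Crofton formulas are in general not available.
In this article we prove that for mixed volumes the main geometric
consequence of a positive Crofton formula holds nevertheless: flat discs
are minimal.

Fix $0<k<n$ and put $m=n-k$. For convex bodies $L_1,\ldots,L_m$ in $\RR^n$,
not necessarily symmetric, consider the valuation
\begin{equation}\label{eqphi}
 \phi(K)=\binom nk V(K[k],L_1,\ldots,L_m).
\end{equation}
Its Klain function $\Klain_\phi(E)$ is the mixed volume of the projections
of $L_1,\ldots,L_m$ onto $E^\perp$ (notation is collected in
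Section~\ref{secdef}). If all $L_j$ equal a body $L$ with interior points
and $X$ is a smooth, compact, $k$-dimensional surface, then
\begin{equation}\label{eqcontent}
 \int_X\Klain_\phi(T_xX)\;d\calH^k(x)
 =\lim_{\varepsilon\to0^+}\frac{\vol_n(X+\varepsilon L)}{\varepsilon^m}.
\end{equation}
This is Minkowski's area of $X$ relative to $L$, also called anisotropic
Minkowski content; see \cite{frys} for \eqref{eqcontent} and its extensions.

By a \emph{flat disc} we mean a $k$-dimensional convex body
$D\subset\RR^n$, and $\partial D$ is its relative boundary. We compare $D$
with the compact sets which \emph{span} it (Definition~\ref{defspan}).
They include all surfaces with boundary $\partial D$, of any topological
type, orientable or not.

\begin{QuestionA}[Minimality for the relative area]
Is it true that
\begin{equation}\label{eqA}
 \int_X\Klain_\phi(T_xX)\;d\calH^k(x)\geq\phi(D)
\end{equation}
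for every $k$-rectifiable set $X$ which spans $D$?
\end{QuestionA}

In view of \eqref{eqcontent}, one may ask for more, namely for an
inequality which holds before passing to the limit.

\begin{QuestionB}[Minimality for the parallel volume]
Is it true that
\begin{equation}\label{eqB}
 \vol_n(X+L)\geq\vol_n(D+L)
\end{equation}
for every convex body $L$ and every compact set $X$ which spans $D$?
\end{QuestionB}

The problem of whether flats minimize a given area goes back to Busemann,
see \cite{BS}. There are two classical approaches to it. The first uses a
Crofton formula
$$\phi(K)=\int_{\Grass_k}\vol_k(K|E)\;d\mu(E).$$
If $\mu\geq0$, which is the case when the $L_j$ are zonoids, then
\eqref{eqA} follows by projecting. But if all $L_j$ equal a centrally
symmetric polytope, then not even a signed measure $\mu$ exists, unless the
$(m+1)$-faces of the polytope are centrally symmetric
\cite[Theorem 3.4 and the proof of Corollary 4.4]{PW}.

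The second approach uses calibrations. It applies to oriented surfaces and
requires that $\Klain_\phi$ extends to a convex function on
$\bigwedge^k\RR^n$. This is so for $k=1$ and $k=n-1$. However, Busemann,
Ewald, and Shephard \cite{BES} discovered in 1963 that projection functions
of convex bodies are not convex in this sense, already for $k=2$ and $n=4$.

The closest earlier results concern two other areas in normed spaces, and
surfaces of dimension two. Burago and Ivanov proved that flat discs
minimize the Holmes--Thompson area among topological discs \cite{BI02}, and
the Hausdorff measure among all surfaces \cite{BI12}. For the relative
area of a general body we know of no earlier answer to Question~A for any
$2\leq k\leq n-2$. We show that both questions have a positive answer,
without restriction on dimension, codimension, or topology.

\begin{theorem*}
If the compact set $X\subset\RR^n$ spans the flat disc $D$, then
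$$\vol_n(X+L)\geq\vol_n(D+L)$$
for every convex body $L\subset\RR^n$.
\end{theorem*}

For general mixed volumes we obtain a covering inequality. With a single
covering body it reduces to the monotonicity of mixed volumes.

\begin{theorem*}
If the convex bodies $K_1,\ldots,K_r$ cover a compact set which spans the
flat disc $D$, then
$$V(D[k],L_1,\ldots,L_m)\leq\sum_{i=1}^rV(K_i[k],L_1,\ldots,L_m)$$
for all convex bodies $L_1,\ldots,L_m$. Consequently, \eqref{eqA} holds for
every mixed volume.
\end{theorem*}

In Almgren's existence and regularity theory for the Plateau problem
\cite{almgren68,almgren76}, the basic hypothesis on the integrand is
ellipticity. This is a quantitative form of \eqref{eqA}, required for all
rectifiable sets which cannot be retracted onto $\partial D$.
De Rosa and Kolasi\'nski \cite{DK} pointed out how few elliptic integrands
were known in higher codimension, and they derived strict ellipticity from
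the so-called atomic condition. That condition forces the integrand to be
polyconvex \cite{DLY}, and it is strictly stronger than polyconvexity
\cite{JKL}. Our results provide an elliptic integrand for every $m$-tuple
of smooth convex bodies of positive curvature. Some of these lie beyond the
reach of the atomic condition.

\begin{corollary*}
If $2\leq k\leq n-2$, then there exists a smooth, positive function on
$\Grass_k$ which is elliptic in the sense of Almgren, but not polyconvex.
\end{corollary*}

Previously, Burago and Ivanov \cite[Theorem 5]{BI04} had found, for $k=2$
and $n=4$, a continuous integrand which is not polyconvex and for which
flat discs minimize among integral chains.

The proofs replace calibrations by a dimension count. We regard the lattice
points near a large dilate of $X+L$ as Laurent monomials, and we show that
they interpolate arbitrary data on a certain finite set. The size of this
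set is given by the Bernstein--Kushnirenko theorem. The interpolating
polynomials come from a Bezoutian attached to a chain, whose relevant
values depend only on the boundary of the chain. Several ingredients are
borrowed. Bezoutians of complete intersections are classical, see
\cite{SS}, and so is the relation between mixed volumes and Hilbert
functions, see \cite{kushnirenko,KK}. Bounding the size of a set by
interpolation is familiar from the polynomial method, see e.g.\ \cite{dvir}.
Their use for minimal surfaces appears to be new.

\section{Definitions and Background}\label{secdef}

\subsection{Mixed volumes and Klain functions}

Throughout, $0<k<n$ and $m=n-k$. Let $\calK(\RR^n)$ be the space of
non-empty, compact, convex sets with the Hausdorff metric, and let
$\Grass_k$ be the Grassmannian of $k$-dimensional linear subspaces. We write
$K|E$ for the orthogonal projection of $K$ onto $E$, $\calH^k$ for Hausdorff
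measure, $B^n$ for the unit ball, and $W=[-1,1]^n$.

The mixed volume is normalized by $V(K,\ldots,K)=\vol_n(K)$, and $K[k]$
stands for $k$ copies of $K$. In each argument it is continuous, monotone,
translation-invariant, and Minkowski linear \cite[Chapter 5]{schneider}.
The letter $\phi$ always denotes a valuation of the form \eqref{eqphi}.
By \cite[Theorem 5.3.1]{schneider}, for $K\subset E\in\Grass_k$ we have
\begin{equation}\label{eqklain}
 \phi(K)=\Klain_\phi(E)\vol_k(K),\qquad
 \Klain_\phi(E)=V(L_1|E^\perp,\ldots,L_m|E^\perp),
\end{equation}
where the last mixed volume is taken in $E^\perp$.

\subsection{Spanning sets}

Let $D$ be an oriented flat disc. The linking number of $\partial D$ with
an $m$-cycle in $\RR^n\setminus\partial D$ is the intersection number of
$D$ with that cycle. The following is a variant of the linking condition of
Harrison and Pugh \cite{HP}.

\begin{definition}\label{defspan}
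A compact set $X\supset\partial D$ \emph{spans} $D$ if it meets every
compact, polyhedral $m$-cycle with integer coefficients in
$\RR^n\setminus\partial D$ whose linking number with $\partial D$ is $1$.
\end{definition}

This covers both the homological notion of spanning and that of Almgren.

\begin{lemma}\label{lemspan}
A compact set $X\supset\partial D$ spans $D$ in each of the following cases.
\begin{itemize}
\item[(i)] There is a non-zero element $g$ of an abelian group $G$ such
that $g\,\partial D$ bounds a chain with coefficients in $G$ in every
neighborhood of $X$.
\item[(ii)] $\calH^k(X)<\infty$ and there is no Lipschitz retraction of $X$
onto $\partial D$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a cycle $\Gamma$ with linking number $1$ misses $X$.

In case (i), choose a chain with boundary $g\,\partial D$ which misses
$\Gamma$. Its intersection number with $\Gamma$ equals both $0$ and $g$,
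a contradiction.

In case (ii), Alexander duality turns $\Gamma$ into a class in
$\check H^{k-1}(X;\ZZ)$ with value $\pm1$ on $\partial D$. Since
$\calH^{k+1}(X)=0$, the topological dimension of $X$ is at most $k$. By
Hopf's extension theorem, the identity of $\partial D$ therefore extends to
a continuous map $r\colon X\to\partial D$; see
\cite[Chapters VII and VIII]{HW} for both facts. (For $k=1$ the class is a
locally constant function separating the two points of $\partial D$, and
the existence of $r$ is clear.) Assume $0\in\relint D$, and let $\pi$ be the
orthogonal projection onto the span $E$ of $D$. The map $r-\pi$ is a uniform
limit of Lipschitz maps $X\to E$ vanishing on $\partial D$. Hence there is a
Lipschitz map $X\to E\setminus\{0\}$ which fixes $\partial D$. Composing it
with the radial projection gives a Lipschitz retraction, a contradiction.
\end{proof}

\subsection{Laurent polynomials}

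We say that a Laurent polynomial $\sum_a c_ax^a$ has \emph{exponents in} a
set $S$ if $c_a=0$ for $a\notin S$. The next theorem is due to Bernstein
\cite{bernstein} and Kushnirenko \cite{kushnirenko}. For fields of arbitrary
characteristic see \cite[Chapter VII]{mondal}.

\begin{theorem}[Bernstein and Kushnirenko]\label{thmBK}
Let $\KK$ be an algebraically closed field, let
$S_1,\ldots,S_l\subset\ZZ^l$ be finite and non-empty, and let $f_j$ be a
Laurent polynomial over $\KK$ with exponents in $S_j$. Counted with
multiplicity, the system $f_1=\cdots=f_l=0$ has at most
$$l!\,V(\conv S_1,\ldots,\conv S_l)$$
isolated solutions in $(\KK^\times)^l$. Equality holds for all coefficients
in a non-empty Zariski open set.
\end{theorem}

\begin{remark}\label{remsimple}
If each $S_j$ contains $0$ and the standard basis vectors, then for generic
coefficients the Jacobian determinant is non-zero at all solutions. Indeed,
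for fixed $z\in(\KK^\times)^l$ the linear map sending the coefficients to the
values and first derivatives of the $f_j$ at $z$ is onto. Hence the systems
having $z$ as a degenerate solution form a set of codimension $l+1$, while
$z$ has only $l$ degrees of freedom.
\end{remark}

\begin{theorem}[Chardin \cite{chardin}]\label{thmchardin}
Let $S$ be a reduced projective variety of pure dimension $k$ over an
algebraically closed field of characteristic zero. For $\nu\geq1$, the space
of forms of degree $\nu$ modulo those vanishing on $S$ has dimension at most
$\binom{\nu+k}{k}\deg S$.
\end{theorem}

A lattice polytope $K$ is called \emph{normal} if for all $\nu\geq1$ every
lattice point of $\nu K$ is a sum of $\nu$ lattice points of $K$. If $K$ is
any $n$-dimensional lattice polytope, then $sK$ is normal for all integers
$s\geq n-1$, see \cite[Theorem 2.2.12]{CLS}.

Finally, for a prime $p$ let $R_p$ be the ring of Witt vectors over
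$\overline\FF_p$. We use only that $R_p$ is a complete discrete valuation
ring of characteristic zero, with maximal ideal $pR_p$ and residue field
$\overline\FF_p$. By Hensel's lemma, a solution modulo $p$ of a square
polynomial system lifts to a solution in $R_p$ if its Jacobian determinant
is non-zero modulo $p$.

\section{Interpolation on spanning sets}\label{secinterpol}

In this section we show that the monomials whose exponents lie near a
dilate of a spanning set solve a large interpolation problem.

Let $X$ span $D$. After applying a similarity we may assume that
\begin{equation}\label{eqnormal}
 E=\RR^k\times\{0\},\qquad Q=[0,1]^k\times\{0\},\qquad D\subset\relint Q.
\end{equation}
We put
$$F=Q\setminus\relint D,\qquad Y=X\cup F,\qquad A_N=(NY+W)\cap\ZZ^n.$$

For $a\in\ZZ^n$ and $I=\{i_1<\cdots<i_j\}$, we call
$a+\sum_{i\in I}[0,e_i]$ a $j$-cube \emph{based at} $a$. We identify it with
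$t^a\,e_{i_1}\wedge\cdots\wedge e_{i_j}$, so that the group of integral
cubical $j$-chains becomes
$$C_j=\ZZ[t_1^{\pm1},\ldots,t_n^{\pm1}]\otimes{\textstyle\bigwedge^j}\ZZ^n.$$
The boundary operator is then the $\ZZ[t^{\pm1}]$-linear antiderivation with
$\partial e_i=t_i-1$. The cube $NQ$ corresponds to the chain
\begin{equation}\label{eqQN}
 Q_N=\prod_{i=1}^k\left(1+t_i+\cdots+t_i^{N-1}\right)e_1\wedge\cdots\wedge e_k.
\end{equation}
A \emph{cocycle} with values in an abelian group is a homomorphism on $C_k$
which vanishes on $\partial C_{k+1}$.

The first lemma is the only place where the spanning condition is used.

\begin{lemma}\label{lemprime}
For every $N\geq1$ there is a prime $p$ with the following property. If a
cocycle $\omega$ with values in a torsion-free abelian group $R$ vanishes on
all $k$-cubes based at points of $A_N$, then
$$\omega(Q_N)=\omega(Q_{N+1})\in pR.$$
\end{lemma}

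\begin{proof}
The chain $Q_{N+1}-Q_N$ is a sum of cubes based at lattice points of
$N\partial Q\subset NY$. This gives the equality.

Choose a lattice box containing $NQ$ and all $k$-cubes based at points of
$A_N$. Take the group of $k$-chains in the box. Divide it by the boundaries
of $(k+1)$-chains in the box and by the cubes based at points of $A_N$, and
then by torsion. The result is a finitely generated free abelian group $H$.
On the box, every $\omega$ as in the statement factors through $H$. So it
suffices to show that the class of $Q_N$ lies in $pH$ for some prime $p$.

If not, this class is primitive, and some homomorphism $H\to\ZZ$ maps it to
$1$. This homomorphism is a cocycle on the box. Since the box is
contractible, it has the form $\alpha\circ\partial$ for an integral
$(k-1)$-cochain $\alpha$. Extend $\alpha$ by zero. Then
$\eta=\alpha\circ\partial$ is a finitely supported integral cocycle on $C_k$.
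It satisfies $\eta(Q_N)=1$ and vanishes on the cubes based at points of $A_N$.

For a $k$-cube $\sigma=a+\sum_{i\in I}[0,e_i]$ let
$$\sigma^*=a+\tfrac12\sum_{i\in I}e_i
 +\sum_{i\notin I}\left[-\tfrac12e_i,\tfrac12e_i\right]$$
be the dual $m$-cube, oriented so that $\sigma$ and $\sigma^*$ have
intersection number $1$. Since $\eta$ is a cocycle,
$\Gamma=\sum_\sigma\eta(\sigma)\sigma^*$ is a cycle. Its intersection number
with $NQ$ is $\eta(Q_N)=1$. If $\eta(\sigma)\neq0$, then $a\notin NY+W$, and
so $\sigma^*\subset a+W$ misses $NY$. Thus $\Gamma$ misses both $NX$ and $NF$.
It follows that $\frac1N\Gamma$ misses $X$ and has intersection number $1$
with $D$. This contradicts Definition~\ref{defspan}.
\end{proof}

Next we construct cocycles out of polynomials. Products and quotients of
points of $(R^\times)^n$ are taken coordinatewise.

\begin{lemma}\label{lembezout}
Let $R$ be an integral domain, let $P=(P_1,\ldots,P_m)$ be Laurent
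polynomials in $n$ variables over $R$ with exponents in $\rho W$, and let
$y\in(R^\times)^n$. There is an additive map $c\mapsto\Delta_c$ from $C_k$ to
the Laurent polynomials over $R$ such that the following holds for
$x\in(R^\times)^n$ and $M\geq1$.
\begin{itemize}
\item[(i)] If $\sigma$ is a $k$-cube based at $a$, then $\Delta_\sigma$ has
exponents in $a+m\rho W$.
\item[(ii)] If $P(x)=P(y)$, then $c\mapsto\Delta_c(x)$ is a cocycle.
\item[(iii)] If $P(x)=P(y)$, $x\neq y$, and $x_i^M=y_i^M$ for $i\leq k$, then
$\Delta_{Q_M}(x)=0$.
\item[(iv)] $\Delta_{Q_M}(y)=M^k\det\big(y_i\,\partial_iP_j(y)\big)_{j\leq m,\ i>k}$.
\end{itemize}
\end{lemma}

\begin{proof}
For each lattice point $a\in\rho W$ choose a lattice path $\gamma_a\in C_1$
from $0$ to $a$ inside $\rho W$. Then $\partial\gamma_a=t^a-1$. The
substitution $t=\mathbf1=(1,\ldots,1)$ turns $\gamma_a$ into the vector $a$.
Write $P_j=\sum_ac_{j,a}x^a$ and define
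$$q_j=\sum_ac_{j,a}\,y^a\,\gamma_a=\sum_{i=1}^nq_{ji}(t)\,e_i\in R\otimes C_1.$$
The $q_{ji}$ have exponents in $\rho W$, and
\begin{equation}\label{eqq}
 \partial q_j=\sum_{i=1}^nq_{ji}(t)(t_i-1)=P_j(yt)-P_j(y),\qquad
 q_{ji}(\mathbf1)=y_i\,\partial_iP_j(y).
\end{equation}
For $c\in C_k$ define $\Delta_c$ by
$$c\wedge q_1\wedge\cdots\wedge q_m=\Delta_c(yt)\;e_1\wedge\cdots\wedge e_n.$$
Property (i) is immediate.

If $c'\in C_{k+1}$, then $c'\wedge q_1\wedge\cdots\wedge q_m=0$, since this
product has degree $n+1$. Apply the antiderivation $\partial$ and use
\eqref{eqq}. We find that $\Delta_{\partial c'}(yt)$ lies in the ideal
generated by the $P_j(yt)-P_j(y)$. Putting $t=x/y$ proves (ii).

By \eqref{eqQN},
$$\Delta_{Q_M}(yt)=\prod_{i=1}^k\left(1+t_i+\cdots+t_i^{M-1}\right)
 \det\big(q_{ji}(t)\big)_{j\leq m,\ i>k}.$$
For $t=\mathbf1$ this is (iv). In the situation of (iii), put $t=x/y$. If
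$t_i\neq1$ for some $i\leq k$, then the product vanishes, because $t_i^M=1$.
Otherwise $(t_i-1)_{i>k}$ is a non-zero vector. By \eqref{eqq} it lies in
the kernel of the matrix, so the determinant vanishes.
\end{proof}

We can now prove the interpolation theorem.

\begin{theorem}\label{thminterpol}
Let $L_1,\ldots,L_m$ be lattice polytopes with
$[0,1]^n\subset L_j\subset\rho W$, and put $\beta=m!\,\Klain_\phi(E)$.
For all integers $N\geq1$ and $d\geq0$ there exist an algebraically closed
field $\KK$ of characteristic zero, a number $M\in\{N,N+1\}$, Laurent
polynomials $P_j$ over $\KK$ with exponents in $L_j$, and a finite set
$Z\subset(\KK^\times)^n$ with the following properties.
\begin{itemize}
\item[(i)] $|Z|=\binom{d+m}{m}M^k\beta$, and $x_1^M=\cdots=x_k^M=1$ on $Z$.
\item[(ii)] The differentials of $P_1,\ldots,P_m$ are linearly independent
at each point of $Z$. If $d=0$, then the $P_j$ vanish on $Z$.
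\item[(iii)] Every function $Z\to\KK$ is the restriction of a Laurent
polynomial with exponents in
$$\Omega=NY+d\conv(L_1\cup\cdots\cup L_m)+(m\rho+1)W.$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $p$ be the prime from Lemma~\ref{lemprime}, let $R=R_p$, and let $\KK$ be
an algebraic closure of the field of fractions of $R$. Choose
$M\in\{N,N+1\}$ not divisible by $p$. By Hensel's lemma, the group
$\mu_M\subset R^\times$ of $M$-th roots of unity has $M$ elements. Choose
$\xi_0=0,\xi_1,\ldots,\xi_d\in R$ which are distinct modulo $p$. Put
$$\calI=\{\alpha\in\ZZ_{\geq0}^m:\alpha_1+\cdots+\alpha_m\leq d\},\qquad
 \xi_\alpha=(\xi_{\alpha_1},\ldots,\xi_{\alpha_m}).$$
For $\zeta\in\mu_M^k$ and $\alpha\in\calI$ consider the system
\begin{equation}\label{eqsystem}
 P(\zeta,z)=\xi_\alpha
\end{equation}
of $m$ equations in the $m$ unknowns $z$.

We first choose $P$ modulo $p$. Let $S_j\subset\ZZ^m$ be the projection of
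$L_j\cap\ZZ^n$ onto $E^\perp$. It contains $0$ and the standard basis
vectors, and its convex hull is $L_j|E^\perp$. Over $\overline\FF_p$, the map
$P\mapsto P(\zeta,\cdot\,)-\xi_\alpha$ is an affine surjection onto the space
of systems with exponents in $S_1,\ldots,S_m$. By Theorem~\ref{thmBK},
Remark~\ref{remsimple}, and \eqref{eqklain}, for $P$ in a non-empty Zariski
open set the system \eqref{eqsystem} has exactly $\beta$ solutions in
$(\overline\FF_p^\times)^m$, all non-degenerate. There are finitely many pairs
$(\zeta,\alpha)$, so one $P$ serves for all of them. Lift its coefficients to
$R$, and lift the solutions by Hensel's lemma. Let $Z\subset(R^\times)^n$ be
the set of all points $(\zeta,z)$ obtained in this way. Then (i) and (ii)
hold, and
\begin{equation}\label{equnit}
 M^k\det\big(y_i\,\partial_iP_j(y)\big)_{j\leq m,\ i>k}\in R^\times,
 \qquad y\in Z.
\end{equation}

Suppose that (iii) fails. The matrix $(x^b)$, where $x\in Z$ and
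$b\in\Omega\cap\ZZ^n$, has entries in $R$ and rank less than $|Z|$. Hence
there are $\lambda_x\in R$, not all zero, such that
\begin{equation}\label{eqlambda}
 \sum_{x\in Z}\lambda_xf(x)=0
\end{equation}
for every $f$ with exponents in $\Omega$. After dividing by a power of $p$,
we may assume that $\lambda_y\in R^\times$ for some $y\in Z$.

The polynomials $\prod_{j=1}^m\prod_{s<\alpha_j}(u_j-\xi_s)$, $\alpha\in\calI$,
have degree at most $d$. The one with index $\alpha$ takes a unit value at
$\xi_\alpha$, and it vanishes at $\xi_{\alpha'}$ unless $\alpha'\geq\alpha$
coordinatewise. The matrix of these values is therefore triangular and
invertible over $R$. Hence there is $\ell\in R[u_1,\ldots,u_m]$ of degree at
most $d$ which equals $1$ at $P(y)$ and $0$ at all other points $\xi_\alpha$.

Let $\Delta$ be the map of Lemma~\ref{lembezout} for $P$ and $y$, and define
$$\omega(c)=\sum_{x\in Z}\lambda_x\,\ell(P(x))\,\Delta_c(x)
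 =\sum_{x\in Z,\ P(x)=P(y)}\lambda_x\,\Delta_c(x),\qquad c\in C_k.$$
By the second expression and Lemma~\ref{lembezout}(ii), $\omega$ is a cocycle
with values in $R$. Since $0\in L_j$, the polynomial $\ell\circ P$ has
exponents in $d\conv(L_1\cup\cdots\cup L_m)$. Thus, if $\sigma$ is based at a
point of $A_N$, then $(\ell\circ P)\Delta_\sigma$ has exponents in $\Omega$,
and $\omega(\sigma)=0$ by \eqref{eqlambda}. Lemma~\ref{lemprime} now gives
$\omega(Q_M)\in pR$. On the other hand, Lemma~\ref{lembezout}(iii) gives
$$\omega(Q_M)=\lambda_y\,\Delta_{Q_M}(y),$$
which is a unit by Lemma~\ref{lembezout}(iv) and \eqref{equnit}. This
contradiction proves (iii).
\end{proof}

\begin{remark}
The prime $p$ is needed only because we admit sets such as M\"obius bands.
Suppose that $\partial Q_N$ bounds an integral chain $c$ made of cubes based
at points of $A_N$. Then one can take $\KK=\CC$ and $M=N$, and
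$(\ell\circ P)\Delta_c$ is an explicit polynomial with exponents in $\Omega$
which vanishes on $Z\setminus\{y\}$ but not at $y$.
\end{remark}

\section{Parallel volumes and coverings}\label{secvolume}

We now compare the size of $Z$ with the dimension of the space of
polynomials available in Theorem~\ref{thminterpol}(iii). Taking $d$
proportional to $N$ answers Question~B.

\begin{theorem}\label{thmparallel}
If the compact set $X$ spans the flat disc $D$, then
$$\vol_n(X+L)\geq\vol_n(D+L)$$
for every $L\in\calK(\RR^n)$.
\end{theorem}

\begin{proof}
We use the normalization \eqref{eqnormal} and the notation of
Section~\ref{secinterpol}. Since $X+L$ is compact,
$\vol_n(X+L+\varepsilon W)$ tends to $\vol_n(X+L)$ as $\varepsilon\to0$.
Approximating $L$ from outside and translating, we may therefore assume that
$L$ is a rational polytope with $0$ in its interior. Let $\pr$ be the
quotient map from $\RR^n$ onto the cylinder $\RR^n/(\ZZ^k\times\{0\})$.
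We first prove that
\begin{equation}\label{eqcylinder}
 \vol_n(\pr(Y+L))\geq\vol_m(L|E^\perp)=\vol_n(\pr(Q+L)).
\end{equation}
The equality holds because $\pr(Q+L)=\pr(E+L)$.

Choose an integer $s$ such that $sL$ is a lattice polytope containing
$[0,1]^n$. Apply Theorem~\ref{thminterpol} with $L_1=\cdots=L_m=sL$, with
$d\geq1$, and with $N=sd$. Then
$$\Omega=N(Y+L)+(m\rho+1)W,$$
where $\rho$ does not depend on $d$, and
$$|Z|\geq\frac{d^m}{m!}\,N^k\,m!\,s^m\vol_m(L|E^\perp)=N^n\vol_m(L|E^\perp).$$
Monomials whose exponents are congruent modulo $M\ZZ^k\times\{0\}$ agree on
$Z$. Hence $\Omega\cap\ZZ^n$ meets at least $|Z|$ congruence classes.
For representatives $b\in\Omega$ of different classes, the cubes
$\pr\big(\frac1M(b+[0,1)^n)\big)$ are disjoint. They have volume $M^{-n}$ and
lie in $\pr(Y+L+\frac CNW)$, where $C$ does not depend on $d$. Consequently,
$$\vol_n\Big(\pr\big(Y+L+\tfrac CNW\big)\Big)
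 \geq\Big(\frac{N}{N+1}\Big)^n\vol_m(L|E^\perp).$$
Letting $d\to\infty$ proves \eqref{eqcylinder}.

It remains to remove the contribution of $F$. Put
$$U=\pr(F+L),\qquad G=(D+L)\setminus(\partial D+L).$$
If $z\in G$, then the convex set $(z-L)\cap E$ meets $D$ but not
$\partial D$. So it is a non-empty subset of $\relint D$. The set
$\relint D$ is disjoint from its non-trivial translates under
$\ZZ^k\times\{0\}$, and from all translates of $F$ under this lattice.
It follows that $\pr$ is injective on $G$ and that $\pr(G)\cap U=\emptyset$.
Hence
$$\vol_n(\pr(Q+L))\geq\vol_n(U)+\vol_n(G).$$
Since $\partial D\subset F$, we also have
$$\vol_n(\pr(Y+L))\leq\vol_n(U)+\vol_n\big((X+L)\setminus(\partial D+L)\big).$$
Together with \eqref{eqcylinder}, this gives
$$\vol_n\big((X+L)\setminus(\partial D+L)\big)
 \geq\vol_n\big((D+L)\setminus(\partial D+L)\big).$$
As $\partial D+L$ is contained in both $X+L$ and $D+L$, the theorem follows.
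\end{proof}

For $k=1$, Theorem~\ref{thmparallel} and Lemma~\ref{lemspan}(i) show that a
convex body which is translated from one position to another sweeps out the
least volume when it moves along a straight line.

\begin{corollary}
If $X\subset\RR^n$ is compact and connected, then
$\vol_n(X+L)\geq\vol_n([a,b]+L)$ for all $a,b\in X$ and $L\in\calK(\RR^n)$.
\end{corollary}

For general mixed volumes we take $d=0$. Then $Z$ lies on a $k$-dimensional
variety, and we count monomials modulo its ideal.

\begin{lemma}\label{lemhilbert}
Let $L_j$, $\KK$, $P_j$, and $Z$ be as in Theorem~\ref{thminterpol} with
$d=0$, and let $K$ be an $n$-dimensional normal lattice polytope. For
$\nu\geq1$, the Laurent polynomials with exponents in $\nu K$ restrict to a
space of functions on $Z$ of dimension at most
$$\binom{\nu+k}{k}\,n!\,V(K[k],L_1,\ldots,L_m).$$
\end{lemma}

\begin{proof}
Let $S\subset(\KK^\times)^n$ be the union of the $k$-dimensional irreducible
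components of $\{P=0\}$. By Theorem~\ref{thminterpol}(ii) we have
$Z\subset S$. Since $K$ is normal and $n$-dimensional, the differences of its
lattice points generate $\ZZ^n$. Thus the monomials with exponents in $K$
embed $(\KK^\times)^n$ into a projective space. Let $\overline S$ be the
closure of $S$ in this space.

Generic hyperplanes $H_1,\ldots,H_k$ cut $\overline S$ in $\deg\overline S$
distinct points. These avoid any prescribed subvariety of dimension less than
$k$. So they lie in $S$ and on no other component of $\{P=0\}$. They are
therefore isolated solutions of a system of $n$ equations with exponents in
$L_1,\ldots,L_m,K,\ldots,K$. Theorem~\ref{thmBK} gives
$$\deg\overline S\leq n!\,V(K[k],L_1,\ldots,L_m).$$
By normality, every Laurent polynomial with exponents in $\nu K$ is a form of
degree $\nu$ in the monomials with exponents in $K$. Now apply
Theorem~\ref{thmchardin}.
\end{proof}

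\begin{theorem}\label{thmcover}
If $K_1,\ldots,K_r\in\calK(\RR^n)$ cover a compact set $X$ which spans the
flat disc $D$, then
$$\phi(D)\leq\phi(K_1)+\cdots+\phi(K_r)$$
for every valuation $\phi$ of the form \eqref{eqphi}.
\end{theorem}

\begin{proof}
Assume \eqref{eqnormal}. Both sides are continuous, homogeneous, and
translation-invariant in each $L_j$. So we may assume that the $L_j$ are
lattice polytopes containing $[0,1]^n$. The set $F$ can be covered by finitely
many cubes in $E$ whose total volume is arbitrarily close to
$1-\vol_k(D)$. By \eqref{eqklain}, it therefore suffices to show that
\begin{equation}\label{eqcoverY}
 Y\subset K_1\cup\cdots\cup K_r\quad\Longrightarrow\quad
 \Klain_\phi(E)\leq\sum_{i=1}^r\phi(K_i).
\end{equation}

After enlarging the $K_i$ slightly, we may assume that they are
$n$-dimensional rational polytopes which cover a neighborhood of $Y$. Choose
an integer $s$ such that all $sK_i$ are normal lattice polytopes. Apply
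Theorem~\ref{thminterpol} with $d=0$ and $N=s\nu$. For large $\nu$, the set
$\Omega=NY+(m\rho+1)W$ is covered by the polytopes $\nu(sK_i)$. Hence
Theorem~\ref{thminterpol} and Lemma~\ref{lemhilbert} give
$$(s\nu)^k\,m!\,\Klain_\phi(E)\leq|Z|
 \leq\binom{\nu+k}{k}\,n!\,s^k\sum_{i=1}^rV(K_i[k],L_1,\ldots,L_m).$$
Dividing by $(s\nu)^km!$ and letting $\nu\to\infty$, we obtain
\eqref{eqcoverY}.
\end{proof}

\section{Ellipticity and convexity of Klain functions}\label{secelliptic}

We call a compact set $X$ \emph{$k$-rectifiable} if $\calH^k(X)<\infty$ and
$\calH^k$-almost all of $X$ is covered by countably many $k$-dimensional
$C^1$ submanifolds. Such a set has an approximate tangent plane $T_xX$ at
almost every point, see \cite[3.2.19 and 3.2.29]{federer}. For a continuous
function $\Psi$ on $\Grass_k$ we abbreviate
$\int_X\Psi=\int_X\Psi(T_xX)\,d\calH^k(x)$.
The following theorem answers Question~A.

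\begin{theorem}\label{thmarea}
If the $k$-rectifiable compact set $X$ spans the flat disc $D$, then
$$\int_X\Klain_\phi\geq\int_D\Klain_\phi$$
for every valuation $\phi$ of the form \eqref{eqphi}.
\end{theorem}

\begin{proof}
Let $0<\varepsilon<1$. Split $X$ into disjoint Borel sets $X_0,X_1,\ldots$
such that $\calH^k(X_0)=0$ and each $X_i$, $i\geq1$, lies in the graph of an
$\varepsilon$-Lipschitz map $E_i\to E_i^\perp$ with $E_i\in\Grass_k$.
The valuation $\phi$ is homogeneous of degree $k$ and uniformly continuous on
bounded families of convex bodies. Hence there is $\eta=\eta(\varepsilon)$,
tending to $0$ with $\varepsilon$, such that
\begin{equation}\label{eqplate}
 \phi(C+\varepsilon\sqrt k\,wB^n)\leq(\Klain_\phi(E_i)+\eta)\vol_k(C)
\end{equation}
for every $i\geq1$ and every cube $C\subset E_i$ of side length $w$. Since
$\Klain_\phi$ is uniformly continuous, we may also assume that
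$\Klain_\phi(E_i)\leq\Klain_\phi(T_xX)+\eta$ for almost all $x\in X_i$.

Cover $X_i|E_i$ by countably many cubes $C\subset E_i$ of total volume at
most $\calH^k(X_i)+2^{-i}\varepsilon$. The part of $X_i$ above $C$ lies in the
interior of a translate of the body in \eqref{eqplate}. Cover $X_0$ by
countably many open balls such that the values of $\phi$ on their closures
sum to at most $\varepsilon$. By compactness, finitely many of all these
bodies cover $X$. Theorem~\ref{thmcover} yields
$$\phi(D)\leq\int_X\Klain_\phi+2\eta\,\calH^k(X)
 +\varepsilon\,(\max\Klain_\phi+\eta+1).$$
Now let $\varepsilon\to0$.
\end{proof}

Applied to graphs, the theorem gives a large class of integrands which are
quasiconvex in the sense of Morrey.

\begin{corollary}
For every convex body $L\subset\RR^k\times\RR^m$, the function
$$f(A)=\vol_m\big(\{v-Au:(u,v)\in L\}\big),\qquad A\in\RR^{m\times k},$$
is quasiconvex. That is, $\int_{[0,1]^k}f(Dg)\geq f(A)$ for every Lipschitz map
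$g\colon[0,1]^k\to\RR^m$ which agrees with $A$ on the boundary.
\end{corollary}

\begin{proof}
Take $L_1=\cdots=L_m=L$ and let $E_A$ be the graph of $A$. Then
$$f(A)=\det(I+AA^T)^{1/2}\vol_m(L|E_A^\perp)
 =\det(I+A^TA)^{1/2}\,\Klain_\phi(E_A).$$
By the area formula, $\int f(Dg)$ is the integral of $\Klain_\phi$ over the
graph of $g$. By Lemma~\ref{lemspan}(i), this graph spans the graph of $A$
over $[0,1]^k$. Apply Theorem~\ref{thmarea}.
\end{proof}

A positive, continuous function $\Psi$ on $\Grass_k$ is \emph{elliptic in the
sense of Almgren} if there is $c>0$ such that
\begin{equation}\label{eqalmgren}
 \int_X\Psi-\int_D\Psi\geq c\,\big(\calH^k(X)-\calH^k(D)\big)
\end{equation}
for every flat $k$-dimensional ball $D$ and every $k$-rectifiable compact set
$X\supset\partial D$ which admits no Lipschitz retraction onto $\partial D$;
see \cite[IV.1(7)]{almgren76} and \cite[Section 4]{DK}.

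\begin{corollary}\label{corelliptic}
Suppose that each $L_j$ has a ball of positive radius as a Minkowski summand.
This is the case, for example, if the $L_j$ have $C^2$ boundaries of positive
curvature. Then $\Klain_\phi$ is elliptic in the sense of Almgren.
\end{corollary}

\begin{proof}
Write $L_j=L_j'+\delta B^n$ with $\delta>0$. By multilinearity,
$\Klain_\phi$ is the sum of the constant $c=\delta^m\vol_m(B^m)$ and of
finitely many Klain functions of mixed volumes. By Lemma~\ref{lemspan}(ii),
Theorem~\ref{thmarea} applies to each of the latter. Adding the resulting
inequalities gives \eqref{eqalmgren}.
\end{proof}

We finally show that these results cannot be obtained from calibrations.
Extend a function $\Psi$ on $\Grass_k$ to the simple $k$-vectors by
$$\Psi(v_1\wedge\cdots\wedge v_k)
 =|v_1\wedge\cdots\wedge v_k|\,\Psi(\operatorname{span}\{v_1,\ldots,v_k\}).$$
Then $\Psi$ is called \emph{polyconvex} if this extension is the restriction
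of a convex function on $\bigwedge^k\RR^n$. That projection functions need not
be polyconvex is due to Busemann, Ewald, and Shephard \cite{BES}. We include a
short computation, with an example of the kind used by Burago and Ivanov
\cite{BI02}.

\begin{corollary}\label{cornonconvex}
Let $2\leq k\leq n-2$. There is an origin-symmetric convex body
$L\subset\RR^n$ such that $\Psi(E)=\vol_m(L|E^\perp)$ is smooth, positive, and
elliptic in the sense of Almgren, but not polyconvex.
\end{corollary}

\begin{proof}
For a linear surjection $T\colon\RR^n\to\RR^m$, let $\tau(T)$ be the Hodge
dual of the wedge product of the rows of $T$. This is a simple $k$-vector
representing $\ker T$, and $\Psi(\tau(T))=\vol_m(TL)$.

Write $\RR^n=\CC\times\CC\times\RR^{k-2}\times\RR^{m-2}$ and put $b=1/10$.
Let $T_1$, $T_2$, and $T_\pm$ map $(z_1,z_2,u,v)$ to
$$(z_1,v),\qquad(z_2,v),\qquad\text{and}\qquad(z_1\pm b\bar z_2,v),$$
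respectively. Expanding the wedge products, we find
$$2\tau(T_1)=\tau(T_+)+\tau(T_-)+2b^2\tau(T_2).$$
Therefore, if $\Psi$ is polyconvex, then
\begin{equation}\label{eqpoly}
 2\vol_m(T_1L)\leq\vol_m(T_+L)+\vol_m(T_-L)+2b^2\vol_m(T_2L).
\end{equation}

Consider first
$$L=\conv\{(e^{i\theta},e^{3i\theta}):\theta\in\RR\}
 \times\{0\}\times\left[-\tfrac12,\tfrac12\right]^{m-2}.$$
Here $\vol_m(T_1L)=\vol_m(T_2L)=\pi$. The curves
$\gamma_\pm(\theta)=e^{i\theta}\pm be^{-3i\theta}$ have rotation index one,
since $3b<1$, and
$$\operatorname{Im}\big(\overline{\gamma_\pm'}\,\gamma_\pm''\big)
 =1-27b^2\pm6b\cos4\theta>0.$$
So they are convex curves. They enclose the area $\pi(1-3b^2)$, which is thus
the value of $\vol_m(T_\pm L)$. The right-hand side of \eqref{eqpoly} equals
$2\pi(1-2b^2)$, and the left-hand side equals $2\pi$. Hence \eqref{eqpoly}
fails.

By continuity, it still fails when $L$ is replaced by a sufficiently close
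origin-symmetric body with smooth boundary of positive curvature. For such a
body $\Psi$ is smooth and positive, and it is elliptic by
Corollary~\ref{corelliptic}.
\end{proof}

\begin{remark}
The atomic condition implies polyconvexity \cite{DLY}, so the integrands of
Corollary~\ref{cornonconvex} do not satisfy it. Moreover, by a theorem of
Burago and Ivanov \cite[Theorem 3]{BI04}, for each of them there are a flat
disc $D$ and an integer $q\geq2$ such that $q\,\partial D$ bounds an integral
chain whose $\Psi$-area, counted with multiplicity, is less than
$q\int_D\Psi$. Thus Theorem~\ref{thmarea} has no version with multiplicities.
\end{remark}

\begin{remark}
Theorems~\ref{thmcover} and~\ref{thmarea} pass to sums and limits. They
therefore hold on the closed convex cone of valuations generated by the mixed
volumes. We make no claim about the Holmes--Thompson area, whose integrand is
the volume of the projection onto $E$ rather than onto $E^\perp$, or about
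the Hausdorff measure of a normed space.
\end{remark}

\end{document}
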